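\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}

\title[Infinitely many gravitational geons]{Infinitely many gravitational geons in Kaluza--Klein and anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct regular, localized solutions of the vacuum Einstein equations that are periodic in time and not stationary. On $\R^{1+3}\times T^d$, where $T^d$ is any flat torus with $d\geq 5$, there are Ricci-flat solutions of every amplitude and with any number of nodes. They accumulate at the flat metric, which is therefore not asymptotically stable in the energy norm. For a negative cosmological constant, we prove the existence of five-dimensional geons and black resonators, previously found by numerical and perturbative methods.
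\end{abstract}

\section{Introduction}
A geon is a regular lump of radiation held together by its own gravity \cite{Whe}. Brill and Hartle \cite{BH} found an approximate geon made of gravitational waves alone. It is an old problem to decide whether the vacuum equations admit an exact one, that is, a non-flat, localized, time-periodic solution with trivial topology. In the asymptotically flat four-dimensional case the known answers are negative. Stationary solutions of this kind are excluded by \cite{Lic}, and time-periodic solutions are stationary near infinity \cite{AS}.

Two other boundary conditions can confine gravitational waves. The first is that of Kaluza--Klein theory, where waves that depend on the compact directions acquire a mass. Einstein and Pauli \cite{EP} ruled out regular stationary particles in the five-dimensional theory, and the solitons found later \cite{GP,Sor} are supported by non-trivial topology; see also \cite{GW}. Small, strongly localized perturbations of the vacuum disperse in the cases treated in \cite{ABWY,HSW}. The second is the reflecting condition at the boundary of anti-de Sitter (AdS) space. Here geons were predicted by perturbation theory \cite{DHS} and computed numerically \cite{HS,IM}. The same is true of black resonators \cite{DSW,IM}, which are time-periodic vacuum black holes. The existence theorems known to us require matter \cite{BW,CSR,CDK} or concern model equations \cite{CS}. To our knowledge, no vacuum geon had been proved to exist in either setting.

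In this article, we prove existence in both. We adapt the method that Chi \cite{Chi} used for non-collapsed steady Ricci solitons, which builds on Appleton \cite{App}. One weakens the symmetry of a cohomogeneity one ansatz so that a squashing variable appears. One then finds a region on which solutions are controlled and which they can leave in only two ways. A shooting argument yields a solution that never leaves. In our case the squashing rotates in time, and the solution that never leaves is the geon.

We call a spacetime \emph{non-stationary} if no neighborhood of infinity of the form $\{R>R_1\}$ carries a timelike Killing field, where $R$ is the radial coordinate.

\begin{theorem}\label{thm_1}
Let $T^d$ be a flat torus with $d\geq5$, and let $g_0$ be the flat Lorentzian product metric on $\R_t\times\R^3_x\times T^d$. For each $a>0$ and each integer $k\geq0$, this manifold admits a real analytic Ricci-flat Lorentzian metric $g(a,k)$ such that
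\begin{enumerate}
\item $g(a,k)$ is globally hyperbolic and geodesically complete;
\item $g(a,k)-g_0=O(|x|^{-1})$, each $x$-derivative gains a factor $|x|^{-1}$, and the ADM mass is positive;
\item $g(a,k)$ is periodic in $t$ and non-stationary.
\end{enumerate}
\end{theorem}

The parameter $a$ is the squashing of the torus at $x=0$, and it need not be small. The integer $k$ counts the spheres on which the squashing vanishes. The theorem covers all spacetime dimensions from nine on. Letting $a$ tend to zero gives the following result.

\begin{theorem}\label{thm_2}
Fix $k$, and let $(\gamma_a,K_a)$ be the initial data of $g(a,k)$ on $\{t=0\}$. Let $e$ be the flat metric on $\R^3\times T^d$. As $a\to0$, the mass tends to zero, $g(a,k)\to g_0$ uniformly with all derivatives, and
$$\|\langle x\rangle^{\nu}\nabla(\gamma_a-e)\|_{H^s}+\|\langle x\rangle^{\nu}K_a\|_{H^s}\to0\qquad\text{for all }s\geq0\text{ and }0\leq\nu<\tfrac12.$$
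Each $g(a,k)$ has a complete timelike geodesic along which a parallel component of the curvature is a non-zero constant. Hence $g_0$ is not asymptotically stable in any of these norms.
\end{theorem}

This is compatible with \cite{ABWY,HSW}, where the data are small in norms with stronger weights.

We turn to the equation $\Ric=-4g$ in five dimensions. A metric is \emph{asymptotically AdS} if it differs from
$$g_{\mathrm{AdS}}=-(1+R^2)dt^2+(1+R^2)^{-1}dR^2+R^2g_{\mathbb S^3}$$
by $O(R^{-4})$ in an orthonormal frame. Periodicity refers to these coordinates. Let $\Omega_k=\frac{k+3}{2}$.

\begin{theorem}\label{thm_3}
For each $k\geq0$ and each sufficiently small $\epsilon>0$, there is a real analytic, asymptotically AdS, non-stationary solution of $\Ric=-4g$ on $\R\times\R^4$ with a period $\frac{\pi}{2\Omega}$ in $t$. As $\epsilon\to0$, the solutions converge to $g_{\mathrm{AdS}}$ and $\Omega\to\Omega_k$.
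\end{theorem}

\begin{theorem}\label{thm_4}
Let $k\geq0$ and let $\rho_+>0$ be sufficiently small. For each sufficiently small $\epsilon>0$, there is a real analytic, asymptotically AdS, non-stationary solution of $\Ric=-4g$ on $\R\times(R_0,\infty)\times\mathbb S^3$ that extends analytically across a non-degenerate Killing horizon at $R=R_0$. It has a period $\frac{\pi}{2\Omega}$ in $t$, where $|\Omega-\Omega_k|<\frac14$. As $\epsilon\to0$, the solutions subconverge to a Myers--Perry--AdS black hole with horizon parameter $\rho_+$.
\end{theorem}

Thus an asymptotically AdS vacuum black hole bounded by a Killing horizon need not be stationary. The table places these results among the earlier ones. We do not treat $d\leq4$ or four-dimensional AdS, and we do not study the stability of the new solutions.

\begin{table}[h]
\centering\small
\begin{tabular}{lll|l}
Solution & Infinity & Status & Source\\
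\hline\hline
boson star (with matter) & flat, AdS & proved & \cite{BW,CDK}\\
stationary vacuum soliton & Kaluza--Klein & explicit, non-trivial topology & \cite{GP,Sor}\\
vacuum geon & AdS & perturbative, numerical & \cite{DHS,HS,IM}\\
black resonator & AdS & numerical & \cite{DSW,IM}\\
\hline
vacuum geon & Kaluza--Klein & proved, all amplitudes & Theorem \ref{thm_1}\\
vacuum geon & AdS$_5$ & proved, small amplitudes & Theorem \ref{thm_3}\\
black resonator & AdS$_5$ & proved, small amplitudes & Theorem \ref{thm_4}\\
\hline
\end{tabular}
\end{table}

Several ingredients come from earlier work. Squashed spheres were used to evade Birkhoff's theorem in \cite{BCS}. Our AdS ansatz is that of Ishii and Murata \cite{IM}, and a rotating torus appears in \cite{GIM}. Approximate geons of massive gravitons were studied in \cite{AMMO}. The counting of zeros by shooting follows the pattern of \cite{MTW,BW}.

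The paper is organized as follows. Section 2 derives the two systems of ODEs, and Section 3 solves them near a center or a horizon. Section 4 contains the shooting arguments. When the cosmological constant $\Lambda$ vanishes, a monotone energy gives a trichotomy that is valid for all amplitudes. When $\Lambda<0$, we shoot in two parameters and control one of them by a barrier function that vanishes on the Myers--Perry solutions. Section 5 determines the behavior at infinity and completes the proofs.

\section{Cohomogeneity one equation}
A dot denotes the derivative in the radial arc length $r$. In both cases $V$ is the volume density of the level sets of $r$, and we write $H=\dot V/V$ and $\Delta u=\ddot u+H\dot u$.

\subsection{$\Lambda=0$}
The metrics of determinant one on $\R^2$ form a hyperbolic plane, with polar coordinates
$$\gamma(\varphi,\theta)=\cosh\varphi\,(dy_1^2+dy_2^2)+\sinh\varphi\,\big(\cos\theta\,(dy_1^2-dy_2^2)+2\sin\theta\,dy_1dy_2\big).$$
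We have $\tr(\gamma^{-1}d\gamma)^2=2(d\varphi^2+\sinh^2\varphi\,d\theta^2)$. For $\kappa\in[0,1]$ and functions $N,R,c,\varphi$ of $r$, consider the nine-dimensional metric
\begin{equation}\label{eqn_ansatz}
\begin{split}
g&=\bar g+G,\qquad \bar g=-N^2dt^2+dr^2+R^2g_{\mathbb S^2}+c^2dz^2,\\
G&=\gamma(\varphi,t+\kappa z)\oplus\gamma(\varphi,t-\kappa z).
\end{split}
\end{equation}
It describes two waves that travel in opposite directions along $z$ and are polarized in different planes. Since $\det G=1$, the standard reduction formulas say that $g$ is Ricci-flat if and only if $G$ is a wave map on $\bar g$ and $\Ric(\bar g)=\frac14\tr(G^{-1}dG)^2$. The $dt\,dz$ terms of the two waves cancel, so the second condition reads
$$\Ric(\bar g)=d\varphi^2+\sinh^2\varphi\,(dt^2+\kappa^2dz^2).$$
Put $V=NcR^2$, $A=N^{-2}$ and $B=\kappa^2c^{-2}$. The equations become
\begin{equation}\label{eqn_system}
\begin{aligned}
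\Delta\log N&=A\sinh^2\varphi,& \Delta\log c&=-B\sinh^2\varphi,\\
\Delta\log R&=R^{-2},& \Delta\varphi&=(B-A)\sinh\varphi\cosh\varphi,
\end{aligned}
\end{equation}
together with the conservation law
\begin{equation}\label{eqn_conservation}
H^2-|L|^2=2R^{-2}+E,\qquad E:=\dot\varphi^2+(A-B)\sinh^2\varphi.
\end{equation}
Here $|L|^2=(\dot N/N)^2+(\dot c/c)^2+2(\dot R/R)^2$. They imply
\begin{equation}\label{eqn_HE}
\dot H=-|L|^2-\dot\varphi^2,\qquad \dot E=-2H\dot\varphi^2+(\dot A-\dot B)\sinh^2\varphi.
\end{equation}
We impose a regular center:
\begin{equation}\label{eqn_initial}
(N,c,R,\varphi,\dot N,\dot c,\dot R,\dot\varphi)(0)=(1,1,0,a,0,0,1,0),\qquad a>0.
\end{equation}
Define $p=V\dot N/N$ and $q=-V\dot c/c$. Then
\begin{equation}\label{eqn_pq}
p=\int_0^rVA\sinh^2\varphi,\qquad q=\int_0^rVB\sinh^2\varphi,\qquad NcR\dot R=\int_0^rNc.
\end{equation}
In particular, $N$ and $R$ increase, $c$ is non-increasing, and $\dot A-\dot B<0$ for $r>0$. The conservation law can be rewritten as
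\begin{equation}\label{eqn_square}
\Big(\dot R+\frac{R(p-q)}{V}\Big)^2=1+R^2\Big(\frac E2+\frac{p^2-pq+q^2}{V^2}\Big).
\end{equation}

\subsection{$\Lambda<0$}
Let $e_1,e_2,e_3$ be a left-invariant orthonormal frame on the unit sphere $SU(2)$, with $[e_1,e_2]=2e_3$ and its cyclic permutations. Let $\sigma_i$ be the dual coframe. Following \cite{IM}, consider
\begin{equation}\label{eqn_ansatz2}
g=-N^2dt^2+dr^2+\rho^2(e^{\varphi}\sigma_1^2+e^{-\varphi}\sigma_2^2)+c^2(\sigma_3+h\,dt)^2.
\end{equation}
Now $V=N\rho^2c$. Put $J=\rho^2c^3\dot h/N$ and $j=J/(\rho^2c^2)$. The ansatz is invariant under the sign changes of $(\sigma_1,\sigma_2)$ and of $(t,\sigma_2,\sigma_3)$. Hence the Ricci tensor has the same six components as $g$. The level sets of $r$ have scalar curvature
$$S=\frac{8\cosh\varphi}{\rho^2}-\frac{2c^2}{\rho^4}-8\sinh^2\varphi\Big(\frac1{c^2}-\frac{h^2}{N^2}\Big).$$
The equation $\Ric=-4g$ is the zero-energy Euler--Lagrange system of
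$$V\Big(H^2-\frac{\dot N^2}{N^2}-2\frac{\dot\rho^2}{\rho^2}-\frac{\dot c^2}{c^2}-\frac{\dot\varphi^2}2+\frac{j^2}2+S+12\Big).$$
Explicitly,
\begin{align}
\Delta\log N&=4+\frac{j^2}{2}+\frac{8h^2\sinh^2\varphi}{N^2},\label{eqn_N}\\
\Delta\log\rho&=4+\frac{4\cosh\varphi}{\rho^2}-\frac{2c^2}{\rho^4},\qquad
\Delta\log c=4+\frac{2c^2}{\rho^4}-\frac{8\sinh^2\varphi}{c^2}-\frac{j^2}2,\label{eqn_rhoc}\\
\Delta\varphi&=8\sinh2\varphi\Big(\frac1{c^2}-\frac{h^2}{N^2}\Big)-\frac{8\sinh\varphi}{\rho^2},\qquad
\dot J=\frac{16\rho^2c\,h\sinh^2\varphi}{N},\label{eqn_phiJ}\\
\frac{2\ddot\rho}{\rho}+\frac{\ddot c}{c}&=\frac{\dot N}{N}\Big(\frac{2\dot\rho}{\rho}+\frac{\dot c}{c}\Big)-\frac{\dot\varphi^2}{2}-\frac{8h^2\sinh^2\varphi}{N^2}.\label{eqn_Ray}
\end{align}
We use $R=(\rho^2c)^{1/3}$ as the independent variable, and a prime denotes $d/dR$. Set
$$\psi=\log(c/\rho),\qquad F=\dot R^2,\qquad N=e^{\delta}\sqrt F,\qquad \varphi=\epsilon\chi.$$
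Then $\Delta u=e^{-\delta}R^{-3}(e^\delta R^3Fu')'$. The equations \eqref{eqn_rhoc} give a first order equation for $F$, through $\Delta\log R$, and a second order equation for $\psi$. The equations \eqref{eqn_phiJ} give a second order equation for $\chi$ and a first order equation for $J$. Finally, \eqref{eqn_Ray} and the definition of $J$ become
\begin{equation}\label{eqn_delta}
\delta'=\frac R3\Big(\frac{\varphi'^2}2+\frac{2\psi'^2}{3}+\frac{8h^2\sinh^2\varphi}{e^{2\delta}F^2}\Big),\qquad h'=\frac{e^\delta J}{\rho^2c^3}.
\end{equation}
This is a closed system, analytic in $\epsilon$ also at $\epsilon=0$. It implies \eqref{eqn_N}. Indeed, it gives $\Ric+4g=f\,(-N^2dt^2+dr^2)$ for some function $f$, and the Bianchi identity then gives $f\dot R=0$.

At $\epsilon=0$ the metric is $U(2)$-invariant, and $\chi$ solves the linear equation
\begin{equation}\label{eqn_linear}
\Delta\chi=\Big(\frac{16}{c^2}-\frac8{\rho^2}-\frac{16h^2}{N^2}\Big)\chi.
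\end{equation}
We record two explicit families with $\epsilon=0$, both depending on a constant $\Omega_0>0$.
\begin{enumerate}
\item AdS space in a rotating frame: $\rho=c=R$, $N^2=F=1+R^2$ and $h=\Omega_0$.
\item The Myers--Perry--AdS black holes with equal spins \cite{HHT}. For small $\rho_+>0$, let $Z_0=\Omega_0^2\rho_+^6/(1+\rho_+^2-\Omega_0^2\rho_+^2)$. Then
\begin{equation}\label{eqn_MP}
\begin{split}
\dot\rho^2&=\rho^{-4}(\rho^2-\rho_+^2)\big(\rho^4+(1+\rho_+^2)\rho^2-Z_0\rho_+^{-2}\big),\qquad c^2=\rho^2+Z_0\rho^{-2},\\
N&=\frac{\rho\dot\rho}{c},\qquad h=\Omega_0\frac{\rho^4-\rho_+^4}{\rho^4+Z_0},\qquad J=4\Omega_0(\rho_+^4+Z_0).
\end{split}
\end{equation}
\end{enumerate}

\section{Local Analysis}
Write $D=x\frac{d}{dx}$. We use the classical theorem of Briot and Bouquet in the following form. Let $\mathcal G(x,u,\mu)$ and $u_0(\mu)$ be analytic, with $\mathcal G(0,u_0(\mu),\mu)=0$. Suppose that no eigenvalue of $\partial_u\mathcal G(0,u_0(\mu),\mu)$ is a positive integer. Then $Du=\mathcal G$ has a unique analytic solution with $u(0)=u_0(\mu)$, and it is jointly analytic in $(x,\mu)$. In this section, $O(x^l)$ means $x^l$ times an analytic function of $x$, the unknowns and the parameters.

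\begin{proposition}\label{prop_local}
The problem \eqref{eqn_system}, \eqref{eqn_initial} has a solution $\xi(a,\kappa)$ for which $N,c,\varphi,R/r$ are even and analytic. It depends analytically on $(a,\kappa)$ and satisfies \eqref{eqn_conservation}.
\end{proposition}
\begin{proof}
Let $x=r^2$, $v=R^2/x$ and $w=d(R^2)/dx$. For $u\in\{\log N,\log c,\varphi\}$, the system reads
$$Dv=w-v,\quad 2Dw=1-w+O(x),\quad Du=xu_x,\quad 4Du_x=\Delta u-\Big(2+\frac{4w}{v}\Big)u_x+O(x),$$
where $\Delta u$ stands for the right side of \eqref{eqn_system}. At $x=0$ take $v=w=1$ and $u_x=\Delta u/6$. The linearization is triangular with eigenvalues $0,-\frac12,-1,-\frac32$, so the theorem applies.

Let $\mathcal E$ be the difference of the two sides of \eqref{eqn_conservation}. The system \eqref{eqn_system} gives $\dot{\mathcal E}=-2H\mathcal E$. Thus $V^2\mathcal E$ is constant, and it tends to zero as $r\to0$.
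\end{proof}

By the parity of these functions, \eqref{eqn_ansatz} is analytic across $r=0$.

\begin{proposition}\label{prop_local2}
For $\Lambda<0$, there are local solutions $\zeta(\rho_+,\Omega_0,b,\epsilon)$, analytic in $\Omega_0$ and in small $(b,\epsilon)$, with the following initial behavior.
\begin{enumerate}
\item If $\rho_+=0$, the metric is analytic across the center $R=0$, where $\delta=0$, $h=\Omega_0$, $\psi\sim bR^2$ and $\chi\sim R^2$.
\item If $\rho_+>0$ is small, the metric is analytic across a non-degenerate Killing horizon. There $h=0$ and $\chi=1$, while $\rho$, $J$, $\delta$ and $e^{-b}c$ take their values in \eqref{eqn_MP}.
\end{enumerate}
For $b=\epsilon=0$, the metric is AdS space in case (1) and \eqref{eqn_MP} in case (2).
\end{proposition}
\begin{proof}
In case (1), let $x=R^2$ and write $(\chi,\psi,F,J)=(x\hat\chi,x\hat\psi,1+x\hat F,x^4\hat J)$. The system becomes
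\begin{gather*}
D(D+3)\hat\chi=O(x),\qquad D(D+3)\hat\psi=O(x),\qquad (D+2)\hat F=2+O(x),\\
(D+4)\hat J=8\epsilon^2he^{-\delta}\hat\chi^2+O(x),\qquad D\delta=O(x),\qquad Dh=O(x).
\end{gather*}
As a first order system, it has the eigenvalues $0,-2,-3,-4$. The values of $\hat\chi,\hat\psi,\delta,h$ at $x=0$ are free. The resulting metric is analytic on $\R\times\R^4$ near the center, since $R\,dR$ and $R^2\sigma_i$ are polynomial $1$-forms.

In case (2), let $R_0$ be the prescribed value of $R$, put $x=R-R_0$, and write $(F,h)=(x\hat F,x\hat h)$. Let $\mathcal F$ be $R$ times the expression for $\Delta\log R$ given by \eqref{eqn_rhoc}. For $u\in\{\chi,\psi\}$, we obtain
$$D\hat F=\mathcal F-\hat F+O(x),\qquad D\hat h=\frac{e^\delta J}{\rho^2c^3}-\hat h,\qquad Du'=\frac{\Delta u-\mathcal Fu'}{\hat F}+O(x),$$
while $D\chi,D\psi,D\delta,DJ$ are $O(x)$. At $x=0$ we have $\hat F=\mathcal F$. This number is positive for \eqref{eqn_MP}, and hence for small $(b,\epsilon)$. The eigenvalues are $0$ and $-1$. After the substitution $dt=dv-e^{-\delta}F^{-1}dR$, the metric is analytic across $x=0$, because $h/F$ is analytic. The hypersurface $x=0$ is a Killing horizon of $\partial_v$, and it is non-degenerate since $\hat F(0)>0$.

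The last assertion follows from uniqueness.
\end{proof}

\section{Global analysis}
\subsection{$\Lambda=0$}
Fix $a>0$. For $\kappa<1$ we have $E(0)>0$. Let $[0,r_*)$ be the largest interval on which $\xi(a,\kappa)$ exists and $E>0$. The region $\{E>0\}$ plays the role of the set $\mathcal B$ in \cite{Chi}. Since $\varphi\not\equiv0$, the functions $\varphi$ and $\dot\varphi$ never vanish together.

\begin{proposition}\label{prop_region}
On $(0,r_*)$ we have
\begin{equation}\label{eqn_bounds}
0<H\leq\frac4r,\qquad \dot E<0,\qquad \int_r^{r_*}\frac{dr}{V}\leq\frac1{NcR}.
\end{equation}
If $r_*<\infty$, the solution extends beyond $r_*$, and $E(r_*)=0$, $\dot E(r_*)<0$, $\varphi(r_*)\neq0$.
\end{proposition}
\begin{proof}
By \eqref{eqn_conservation}, we have $H^2\geq|L|^2+2R^{-2}$, so $H$ stays positive. By \eqref{eqn_HE}, we have $\dot H\leq-H^2/4$ and $\dot E<0$. The expression squared in \eqref{eqn_square} equals $R\frac{d}{dr}\log(NcR)$. It starts at $1$ and its square is at least $1$, so it is at least $1$. This means $-\frac{d}{dr}(NcR)^{-1}\geq V^{-1}$, and \eqref{eqn_bounds} follows.

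Let $r_*<\infty$. Since $|L|\leq H$, the functions $N,c,R$ have positive finite limits at $r_*$. Since $\dot\varphi^2\leq-\dot H$, the function $\varphi$ is bounded, and then \eqref{eqn_system} bounds $\dot\varphi$. So the solution extends, and $E(r_*)=0$. We still have $H(r_*)>0$, and hence $\dot E(r_*)<0$. If $\varphi(r_*)=0$, then $E(r_*)=\dot\varphi(r_*)^2>0$, which is impossible.
\end{proof}

\begin{proposition}\label{prop_oscillation}
If $r_*=\infty$ and $\varphi$ has finitely many zeros, then $B>A$ for large $r$.
\end{proposition}
\begin{proof}
Since $A-B$ decreases, we may suppose for a contradiction that $A>B$ everywhere. Changing the sign of $\varphi$ if necessary, assume that $\varphi>0$ on $[r_1,\infty)$.

We first show that $N$ and $c$ lie between positive constants. If $\kappa>0$, this follows from $\kappa^2\leq B<A\leq1$. If $\kappa=0$, then $c\equiv1$ and
$$0<\varphi(r)=\varphi(r_1)+(V\dot\varphi)(r_1)\int_{r_1}^r\frac1V-\int_{r_1}^r\frac1V\int_{r_1}^{r'}VA\sinh\varphi\cosh\varphi.$$
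By \eqref{eqn_bounds}, the double integral is bounded. Since $\sinh\varphi\leq\cosh\varphi$, so is $\log N=\int p/V$.

Now \eqref{eqn_pq} shows that $R$ is comparable to $r$, and $V$ to $r^2$. As $p$ is positive and increasing,
$$A(r)-B(r)\geq A(r)-A(\infty)=\int_r^\infty\frac{2Ap}{V}\geq\frac1{Cr}\qquad\text{for large }r.$$
Thus $\Delta\varphi+\varphi/(Cr)\leq0$. Multiply by $Vf^2/\varphi$, where $f$ has compact support far out, and integrate by parts. We obtain
\begin{equation}\label{eqn_Hardy}
\int V\dot f^2\,dr\geq\frac1C\int\frac{Vf^2}{r}\,dr.
\end{equation}
Take $f=f_0(r/T)$ with $f_0\neq0$ supported in $(1,2)$. The left side is of order $T$ and the right side is of order $T^2$, a contradiction.
\end{proof}

Let $n(\kappa)\leq\infty$ be the number of zeros of $\varphi$ in $[0,r_*)$. For $k\geq0$, divide $[0,1)$ into the three sets
$$\mathcal A_k=\{r_*<\infty,\ n\leq k\},\qquad \mathcal B_k=\{r_*=\infty,\ n\leq k\},\qquad \mathcal C_k=\{n\geq k+1\}.$$

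\begin{lemma}\label{lem_shooting}
The number $\kappa_k=\sup\mathcal C_k$ lies in $(0,1)$ and belongs to $\mathcal B_k$. Moreover, $n(\kappa_k)=k$.
\end{lemma}
\begin{proof}
The zeros of $\varphi$ are simple, and by Proposition \ref{prop_region} the solution leaves $\{E>0\}$ transversally at a point where $\varphi\neq0$. Hence $\mathcal A_k$ and $\mathcal C_k$ are open in $[0,1)$.

If $\kappa=0$, then $B=0$ and $E>0$, so $r_*=\infty$. Proposition \ref{prop_oscillation} gives $n(0)=\infty$, and $0\in\mathcal C_k$. If $\kappa=1$, then $E(0)=0$. By \eqref{eqn_HE}, there is a small $r_0$ with $E(r_0)<0$ and $\varphi>0$ on $[0,r_0]$. This persists for $\kappa$ near $1$, and such $\kappa$ lie in $\mathcal A_k$. Therefore $\kappa_k\in(0,1)$, and it lies in neither open set.

Let $l=n(\kappa_k)\leq k$. By Proposition \ref{prop_oscillation}, choose $r_1$ beyond the last zero with $B(r_1)>A(r_1)$. For $\kappa$ near $\kappa_k$, the function $\varphi$ has exactly $l$ zeros in $[0,r_1]$, and $B>A$ on $[r_1,r_*)$. On the latter interval, \eqref{eqn_system} forbids a positive maximum or a negative minimum of $\varphi$, so there is at most one more zero. Thus $n(\kappa)\leq l+1$. Since $\kappa_k$ is a limit of points of $\mathcal C_k$, we have $l=k$.
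\end{proof}

\subsection{$\Lambda<0$}
Fix $k$, and let $I=[\Omega_k-\frac15,\Omega_k+\frac15]$. We look for solutions along which both $\chi$ and $\psi$ tend to zero.

\begin{proposition}\label{prop_limit}
Let $\rho_+\geq0$ be small. For $\Omega_0\in I$ and small $(b,\epsilon)$, the solution $\zeta(\rho_+,\Omega_0,b,\epsilon)$ exists for all larger $R$. The functions $\chi,\psi,\delta,h$ converge at a polynomial rate, and $F/R^2\to1$. The limits $\chi_\infty,\psi_\infty,\delta_\infty,h_\infty$ depend continuously on the data at any fixed radius, and hence on $(\Omega_0,b,\epsilon)$.
\end{proposition}
\begin{proof}
Let $\tau=\log R$, $x=R^{-2}$, $f=xF$ and $\tilde J=xJ$. For $u\in\{\chi,\psi\}$, we obtain the autonomous analytic system
\begin{gather*}
x_\tau=-2x,\qquad f_\tau=4-(4+\delta_\tau)f+O(x),\qquad fu_{\tau\tau}=-4u_\tau+O(x),\\
\delta_\tau=\tfrac16\epsilon^2\chi_\tau^2+\tfrac29\psi_\tau^2+O(x),\qquad h_\tau=O(x),\qquad \tilde J_\tau=-2\tilde J+16he^{-\delta}f^{-1}\sinh^2\varphi.
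\end{gather*}
The points with $x=\chi_\tau=\psi_\tau=0$, $f=1$ and $\tilde J=8he^{-\delta}\sinh^2\varphi$ form a manifold of critical points, parametrized by $(\chi,\psi,\delta,h)$ and $\epsilon$. Its normal eigenvalues are $-2$ and $-4$. Hence its basin of attraction is open, convergence is exponential in $\tau$, and the limit point depends continuously on the initial point.

For $b=\epsilon=0$ the metric is explicit, and $\chi$ solves the linear equation $f\chi_{\tau\tau}+(4+O(x))\chi_\tau=O(x)\chi$. So these solutions lie in the basin. The claim follows from the compactness of $I$.
\end{proof}

The next proposition uses a barrier that vanishes identically on the explicit solutions. It is the analogue of the functions $F_l$ in \cite{Chi}.

\begin{proposition}\label{prop_barrier}
If $\epsilon=0$ and $b\neq0$ is small, then $\psi_\infty$ has the sign of $b$.
\end{proposition}
\begin{proof}
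If $\rho_+=0$, then $J\equiv0$ and $\Delta\psi=4(e^{2\psi}-1)/\rho^2$. Hence $\psi$ and $\psi'$ keep the sign of $b$.

Let $\rho_+>0$. Then $J$ is constant. Introduce $\lambda$ by $d\lambda=Nc\,dr=e^\delta c\,dR$, and set
$$X=\rho^2,\qquad Y=\rho^2c^2,\qquad P=N^2c^2,\qquad Z=Y-X^2,\qquad U=Z_\lambda/X.$$
These functions are analytic in $\lambda$ up to the horizon, where $P=0$ and $P_\lambda>0$. We have $\Delta u=X^{-1}(XPu_\lambda)_\lambda$. The equations for $\log\rho$ and $\log(Nc)$, and \eqref{eqn_Ray}, become
$$(PX_\lambda)_\lambda=8X+8-\frac{4Y}{X^2},\qquad (XP_\lambda)_\lambda=16X+\frac{4Y}{X^2},\qquad YX_{\lambda\lambda}+XY_{\lambda\lambda}=X_\lambda Y_\lambda.$$
The first two give $P_{\lambda\lambda}=8-8/X+8Y/X^3+PX_{\lambda\lambda}/X$. Differentiate the first equation and substitute this expression. Together with the third equation, we get
$$(XP^2X_{\lambda\lambda})_\lambda=-4PU,\qquad U_\lambda=-\Big(2+\frac Y{X^2}\Big)X_{\lambda\lambda}.$$
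Since $P$ vanishes at the horizon, $X_{\lambda\lambda}$ has the sign of $-U$ for as long as $U$ keeps its initial sign. Thus $U$ keeps that sign, and $|U|$ is non-decreasing.

At the horizon, \eqref{eqn_rhoc} gives
$$XP_\lambda U=\Delta Z=16(Y-X^2)\Big(1+\frac1X\Big)-\frac{J^2}{Y}.$$
The right side vanishes for \eqref{eqn_MP}, where $Z\equiv Z_0$, and it is strictly increasing in $Y$. Hence $U$ has the sign of $b$. Integrating $Z'=XUe^\delta c$, we find that $Z/R^4$ eventually has the sign of $b$ and stays away from zero. Since $Z=\rho^4(e^{2\psi}-1)$, the claim follows.
\end{proof}

\begin{proposition}\label{prop_mode}
Let $b=\epsilon=0$, and let $\rho_+\geq0$ be sufficiently small. Then $\chi_\infty$ has opposite signs at the two endpoints of $I$.
\end{proposition}
\begin{proof}
For $\rho_+=0$, the solution of \eqref{eqn_linear} is $\chi=w\cdot{}_2F_1(1+2\Omega_0,1-2\Omega_0;4;w)$, where $w=R^2/(1+R^2)$. By Gauss's formula,
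\begin{equation}\label{eqn_Gauss}
\chi_\infty=\frac{6}{\Gamma(3-2\Omega_0)\Gamma(3+2\Omega_0)}.
\end{equation}
The only zero of this function in $I$ is $\Omega_k$, and it is simple.

Now fix an endpoint $\Omega_0$ and let $\rho_+\to0$. Once $Z_0\leq\rho_+^4/2$, the formulas \eqref{eqn_MP} give
$$c^2\leq\tfrac32\rho^2,\qquad N^2\geq\tfrac13(1-\rho_+^2/\rho^2),\qquad 0\leq h\leq2\Omega_0(1-\rho_+^2/\rho^2).$$
Hence the coefficient in \eqref{eqn_linear} is at least $\frac{8}{3\rho^2}-192\Omega_0^2$. This is positive for $\rho\leq\rho_1:=(9\Omega_0)^{-1}$. So $\chi$ is positive and increasing there, and $0<\chi/\chi(\rho_1)\leq1$ on $[\rho_+,\rho_1]$.

The coefficients of \eqref{eqn_linear} converge to those of AdS space on compact subsets of $\{\rho>0\}$. Therefore $\chi/\chi(\rho_1)$ subconverges to a positive solution on $(0,\rho_1]$ that is bounded near $0$. The solutions on AdS space behave like $R^2$ or $R^{-4}$ there, so the limit is a positive multiple of the one above. By the continuity in Proposition \ref{prop_limit}, applied at the AdS solution, $\chi_\infty$ has the sign of \eqref{eqn_Gauss} for small $\rho_+$.
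\end{proof}

\begin{lemma}\label{lem_Miranda}
Let $\rho_+\geq0$ be sufficiently small. For each sufficiently small $\epsilon>0$, there is $(\Omega_0,b)$ with $\Omega_0\in I$ and $\chi_\infty=\psi_\infty=0$. These can be chosen so that $b\to0$ as $\epsilon\to0$. If $\rho_+=0$, then also $\Omega_0\to\Omega_k$.
\end{lemma}
\begin{proof}
Choose $b_0>0$ so small that the above propositions apply on $I\times[-b_0,b_0]$ at $\epsilon=0$, and that $\chi_\infty$ has opposite signs on the two sides $\partial I\times[-b_0,b_0]$. By Proposition \ref{prop_barrier}, $\psi_\infty$ has opposite signs on the other two sides. These strict signs persist for small $\epsilon$, and the Poincar\'e--Miranda theorem gives a common zero.

Any limit of such zeros as $\epsilon\to0$ is a common zero for $\epsilon=0$. The last assertions then follow from Proposition \ref{prop_barrier} and \eqref{eqn_Gauss}.
\end{proof}

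\section{Asymptotics}
\subsection{Ricci-flat geons ($\Lambda=0$)}
We consider the solutions $\xi(a,\kappa_k)$ from Lemma \ref{lem_shooting}.

\begin{proposition}\label{prop_tail}
The function $\varphi$ and all its derivatives decay exponentially. The functions $N$ and $c$ have positive finite limits, and there are constants $p_0>q_0>0$ such that, up to errors $O(R^{-2})$,
$$\frac{N}{N(\infty)}=1-\frac{p_0}R,\qquad \frac{c}{c(\infty)}=1+\frac{q_0}{R},\qquad \dot R=1-\frac{p_0-q_0}{R}.$$
All iterated $R\partial_R$-derivatives of $N$, $c$ and $\dot R$ are $O(R^{-1})$.
\end{proposition}
\begin{proof}
Choose $r_1$ and $\mu>0$ with $(B-A)(r_1)\geq\mu^2$. For $r\geq r_1$, the inequality $E>0$ gives $|\dot\varphi|>\mu|\sinh\varphi|$. If $\varphi\dot\varphi\geq0$ at some such point, then $|\varphi|$ blows up at a finite $r$, which is impossible. Hence $\varphi\dot\varphi<0$ and
\begin{equation}\label{eqn_decay}
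|\varphi(r)|\leq|\varphi(r_1)|e^{-\mu(r-r_1)}.
\end{equation}
By \eqref{eqn_system}, $V|\dot\varphi|$ decreases on $[r_1,\infty)$, so $\int_{r_1}^\infty V\dot\varphi^2\leq(V|\varphi\dot\varphi|)(r_1)$. We also have $A\leq1$ and $B\sinh^2\varphi\leq A\sinh^2\varphi+\dot\varphi^2$. Therefore \eqref{eqn_pq} and \eqref{eqn_bounds} give
\begin{equation}\label{eqn_tail}
\begin{gathered}
p(\infty)\leq p(r_1)+V(r_1)\int_{r_1}^\infty\frac{r^4}{r_1^4}\sinh^2\varphi\,dr,\qquad q(\infty)\leq q(r_1)+p(\infty)+(V|\varphi\dot\varphi|)(r_1),\\
\log\frac{N(\infty)}{N(r_1)}\leq\frac{p(\infty)}{(NcR)(r_1)},\qquad \log\frac{c(r_1)}{c(\infty)}\leq\frac{q(\infty)}{(NcR)(r_1)}.
\end{gathered}
\end{equation}
All these quantities are finite, and so $R$ is comparable to $r$ by \eqref{eqn_pq}.

The limit of $V|\dot\varphi|$ is zero, since otherwise $|\varphi|\geq(Cr)^{-1}$. Thus
$$V|\dot\varphi|=\int_r^\infty V(B-A)|\sinh\varphi|\cosh\varphi,$$
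and $\dot\varphi$ decays exponentially. So do $E$, $\dot p$ and $\dot q$.

Let $p_0=p(\infty)/(Nc)(\infty)$ and $q_0=q(\infty)/(Nc)(\infty)$. The expansions follow from \eqref{eqn_square} and
\begin{equation}\label{eqn_Rderiv}
R\partial_R\log N=\frac{p}{NcR\dot R},\qquad R\partial_R\log c=-\frac{q}{NcR\dot R}.
\end{equation}
The derivative bounds follow by induction from \eqref{eqn_square}, \eqref{eqn_Rderiv} and the equation for $\varphi$. Finally, multiply that equation by $V\tanh\varphi$ and integrate by parts. We get
$$p(\infty)-q(\infty)=\int_0^\infty V(A-B)\sinh^2\varphi=\int_0^\infty\frac{V\dot\varphi^2}{\cosh^2\varphi}>0.\qedhere$$
\end{proof}

Since $\dot R>0$, we may use Cartesian coordinates $x\in\R^3$ with $|x|=R$. Rescale $t$ and $z$ so that $N$ and $c$ tend to $1$. Then $\bar g$ tends to the Minkowski metric $\bar g_0$ on $\R^{1+4}$, and $G$ tends to the Euclidean metric $G_0$ on $\R^4$.

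\begin{proposition}\label{prop_small}
Fix $k$. Every sequence $a\to0$ has a subsequence along which $A(\infty)\to1$, $B(\infty)\to1$, $p_0=O(\sqrt a)$, and
$$|\partial^\alpha(\bar g-\bar g_0)|\leq C_\alpha a^{1+|\alpha|/2}(1+\sqrt a|x|)^{-1-|\alpha|},\qquad |\partial^\alpha(G-G_0)|\leq C_\alpha a\,e^{-\mu_0\sqrt a|x|}$$
for all $\alpha$. The constants $C_\alpha$ and $\mu_0>0$ do not depend on $a$.
\end{proposition}
\begin{proof}
Let $s=\sqrt a\,r$, $\kappa^2=1-ab$, $u=\varphi/a$ and $Q=(A-B)/a$. As equations in $s$ for $u$, $a^{-1}\log N$, $a^{-1}\log c$ and $\sqrt aR$, the system \eqref{eqn_system} is analytic in $(a,b)$, including $a=0$. The proof of Proposition \ref{prop_local} applies to it unchanged. At $a=0$ we have $\sqrt aR=s$, and we obtain the Schr\"odinger--Newton system
\begin{equation}\label{eqn_SN}
(s^2u_s)_s=-s^2Qu,\qquad (s^2Q_s)_s=-4s^2u^2,\qquad u(0)=1,\quad Q(0)=b.
\end{equation}

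As $b\to\infty$, we have $u(s/\sqrt b)\to\sin s/s$ and $Q(s/\sqrt b)/b\to1$ locally uniformly. Fix $b_1$ for which $u$ has $k+1$ zeros in an interval $[0,s_0]$ on which $Q>0$. Then $\sqrt{1-ab_1}\in\mathcal C_k$ for small $a$. By the definition of $\kappa_k$, the numbers $(1-\kappa_k^2)/a$ lie in $(0,b_1]$. Pass to a subsequence along which they converge. The rescaled solutions then converge smoothly on compact sets to a solution of \eqref{eqn_SN} with at most $k$ zeros.

We claim that $Q$ becomes negative for this limit. Otherwise $u_s^2+Qu^2$ is non-negative and non-increasing, so the limit exists for all $s$. Moreover, $Q\geq Q(s)-Q(\infty)\geq(Cs)^{-1}$ for large $s$. This contradicts the finiteness of the number of zeros, exactly as in \eqref{eqn_Hardy}.

Hence there are fixed $s_1,\mu_1>0$ such that $B-A\geq a\mu_1^2$ at $r_1=s_1/\sqrt a$. At this radius,
$$V\asymp a^{-1},\quad NcR\asymp a^{-1/2},\quad \varphi=O(a),\quad \dot\varphi=O(a^{3/2}),\quad p,q=O(\sqrt a).$$
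Apply \eqref{eqn_decay} and \eqref{eqn_tail} with $\mu=\mu_1\sqrt a$. We find that $p,q=O(\sqrt a)$ and $\log N,\log c,B-A=O(a)$ on all of $[0,\infty)$.

The rest of the proof of Proposition \ref{prop_tail}, written in the variable $s$, now has constants independent of $a$. For $s\geq s_1$, it shows that $u$ and its $s$-derivatives are $O(e^{-\mu_1s/2})$. It also shows that $N-N(\infty)$, $c-c(\infty)$, $\dot R-1$ and their iterated $R\partial_R$-derivatives are $O(a/s)$.

For $s\leq s_1$, the functions $u$, $a^{-1}\log N$, $a^{-1}\log c$ and $(\dot R-1)/(as^2)$ are even in $s$. They are bounded with all derivatives, by analytic dependence on $a$. Together these bounds give the stated estimates.
\end{proof}

\subsection{Asymptotically AdS solutions ($\Lambda<0$)}
Consider a solution from Lemma \ref{lem_Miranda}. Rescale $t$ so that $\delta_\infty=0$, and call the resulting limit of $h$ the angular velocity $\Omega$. By Proposition \ref{prop_limit}, $\Omega-\Omega_0\to0$ as $\epsilon\to0$. In particular $|\Omega-\Omega_k|<\frac14$, and $\Omega>1$.

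\begin{proposition}\label{prop_AdS}
The functions $\varphi$, $\psi$, $\delta$, $h-\Omega$ and $F/(1+R^2)-1$ are $O(R^{-4})$.
\end{proposition}
\begin{proof}
We have $(e^\delta R^3F\varphi')'=O(R|\varphi|)$ and $\varphi\to0$. Thus a bound $\varphi=O(R^{-l})$ with $0<l\neq2$ improves to $\varphi=O(R^{-\min(l+2,4)})$. Starting from Proposition \ref{prop_limit}, we reach $\varphi=O(R^{-4})$ and $\varphi'=O(R^{-5})$.

Then $J'=O(R\varphi^2)$ is integrable, so $j=O(R^{-4})$. Next, $(e^\delta R^3F\psi')'=O(R|\psi|+R^{-5})$, and the same iteration applies to $\psi$. Now \eqref{eqn_delta} gives $\delta=O(R^{-8})$ and $h-\Omega=O(R^{-4})$. Finally, \eqref{eqn_rhoc} gives $(e^\delta R^2F)'=4R^3+2R+O(R^{-3})$.
\end{proof}

We can now assemble the proofs.

\begin{proof}[Proof of Theorem \ref{thm_1}]
Write $T^d=\R^d/\Gamma$, and choose $\mathbf n\neq0$ with $\langle\mathbf n,\Gamma\rangle\subset2\pi\mathbb Z$. Let $z$ be the Euclidean coordinate along $\mathbf n$. Take the metric \eqref{eqn_ansatz} defined by $\xi(a,\kappa_k)$, normalized as above. Multiply it by $B(\infty)/|\mathbf n|^2$ and dilate all coordinates so that it still tends to the standard flat metric. The two phases become $\omega t\pm|\mathbf n|z$, where $\omega=|\mathbf n|\sqrt{A(\infty)/B(\infty)}$. Add a flat factor $\R^{d-5}$, and identify $\R^4\times\R^{d-5}$ with $\mathbf n^\perp$. The metric is invariant under $\Gamma$, so it descends to a metric $g(a,k)$ with period $2\pi/\omega$.

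The decay in (2) is Proposition \ref{prop_tail}. Before the homothety, the ADM integral per unit volume of the torus equals $(p_0-q_0)+q_0/2$, which is positive.

The lapse lies between positive constants, and the metrics on the $t$-slices are uniformly equivalent to $e$. So the slices are Cauchy hypersurfaces. Along a geodesic, the momentum $\pi_y$ in the directions $\mathbf n^\perp$ is conserved. The $t$-momentum has derivative $-\frac12(\partial_tG^{-1})(\pi_y,\pi_y)$, which is bounded. Since the norm of the velocity is constant, all momenta grow at most linearly in the affine parameter. This proves (1).

Suppose that a Killing field is timelike on $\{R>R_1\}$. Average it over the compact torus of translations along $\mathbf n^\perp$. The result is a timelike Killing field $W+\sum f^i\partial_{y_i}$, where $W$ is a vector field in $(t,x,z)$ and no coefficient depends on $y$. The $yy$-components of the Killing equation give $W(G)=0$. Where $\varphi\neq0$, it follows that $W$ annihilates both phases, and so $W(t)=0$. The field is then tangent to a $t$-slice, a contradiction. This proves (3).
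\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_2}]
It suffices to prove convergence along the subsequences of Proposition \ref{prop_small}. The homothety factor converges, the mass is $O(\sqrt a)$, and $g(a,k)-g_0$ is $O(a)$ with all derivatives. The squares of the weighted norms are bounded by a constant times
$$\int_{\R^3}\langle x\rangle^{2\nu}\Big(a^2e^{-2\mu_0\sqrt a|x|}+a^3(1+\sqrt a|x|)^{-4}\Big)dx=O(a^{\frac12-\nu}).$$

In \eqref{eqn_ansatz}, the submanifold $\{y=0\}$ is totally geodesic and carries the static metric $\bar g$. Its curve $\{x=0,z=0\}$ is a complete timelike geodesic, along which $\partial_t$ and $\partial_{x^1}$ are parallel. Up to sign, the curvature of the plane they span is $\ddot N(0)=\frac13\sinh^2a\neq0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_3} and \ref{thm_4}]
Take the solutions of Lemma \ref{lem_Miranda}, with $\rho_+=0$ and $\rho_+>0$ respectively. Regularity is given by Proposition \ref{prop_local2}, and the limits as $\epsilon\to0$ by Lemma \ref{lem_Miranda}. Pull the metric back by right multiplication with $\exp(-\Omega te_3)$. This replaces $\sigma_3$ by $\sigma_3-\Omega\,dt$ and rotates $(\sigma_1,\sigma_2)$ through the angle $2\Omega t$. The new metric has period $\frac\pi{2\Omega}$, and it is asymptotically AdS by Proposition \ref{prop_AdS}.

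Suppose that a Killing field is timelike on $\{R>R_1\}$. We return to the frame \eqref{eqn_ansatz2} and average over $SU(2)$. This gives a timelike Killing field $W$ whose local flow maps orbits isometrically onto orbits. The flow preserves the orbit volume, and hence $R$. So $W=f_0\partial_t+\sum f_ie_i$, with coefficients depending on $(t,R)$.

The flow also preserves the distribution orthogonal to the orbits. This is spanned by $\partial_R$ and $\partial_t-he_3$, whose bracket is $-h'e_3$. By \eqref{eqn_phiJ}, \eqref{eqn_delta} and the initial conditions, $J$ and $h'$ are positive. Thus the flow preserves the line of $e_3$, which forces $f_1=f_2=0$. The $(e_1,e_2)$-component of the Killing equation now gives $f_3\sinh\varphi=0$. Since $\varphi$ is analytic and not identically zero, $f_3=0$. Hence
$$g(W,W)=f_0^2(c^2h^2-N^2).$$
This is non-negative for large $R$ because $\Omega>1$, a contradiction.
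\end{proof}

\begin{remark}
The solutions retain a helical symmetry. For $\Lambda<0$ it is the field $\partial_t$ of \eqref{eqn_ansatz2}, which is spacelike near infinity. For $\Lambda=0$ it combines $\partial_t$ with rotations of the two polarization planes. That field exists on the universal cover, but it does not descend to the torus.
\end{remark}

\end{document}
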